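\documentclass[a4paper,final]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{The Centres of a Null Family of Circles or Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1980, Talagrand found a set of area zero that contains a circle around every point of a line. By theorems of Mitsis and Wolff, the line cannot be replaced by a set of dimension greater than one. We locate the transition among the sets of dimension one.

In the plane, the centres of a null family of circles can have positive Hausdorff measure for the gauge $t/\log^\alpha(1/t)$ if and only if $\alpha\le2$. In dimension at least three, a set is the set of centres of a null family of spheres if and only if its Riesz $1$-capacity is zero.
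\end{abstract}

\maketitle

\section{Introduction}

In 1976, Stein \cite{St} proved that for $d\ge3$ a null subset of $\R^d$ cannot contain a sphere around every point of a set of positive measure. Bourgain \cite{Bo} and Marstrand \cite{Ma} proved the same for circles in the plane. How large, then, can the set of centres be?

Call $E\subset\R^d$ \emph{packable} if some set of Lebesgue measure zero contains a sphere of positive radius centred at every point of $E$. Talagrand \cite{Ta} showed that a line in the plane is packable. Sets of Hausdorff dimension greater than one are not, as was shown by Mitsis \cite{Mi} for $d\ge3$ and by Wolff \cite{Wo} for $d=2$; see also \cite{Ob} and the survey \cite{Ke}. This leaves open where the transition takes place among the sets of dimension one.

Let $h_\alpha(t)=t/\log^\alpha(1/t)$ for small $t>0$, and let $\cH^{h_\alpha}$ be the corresponding Hausdorff measure. Our main result is the following.

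\begin{theorem}\label{t:plane}
Let $\alpha>0$. There is a packable set $E\subset\R^2$ with $\cH^{h_\alpha}(E)>0$ if and only if $\alpha\le2$.
\end{theorem}

In higher dimensions we describe the packable sets completely. The capacity $C_1(F)$ of a compact set $F$ is the reciprocal of the least energy $\iint|x-x'|^{-1}d\mu\,d\mu$ of a probability measure on $F$. It is extended to open sets from inside, and then to all sets from outside. In $\R^3$ this is the Newtonian capacity.

\begin{theorem}\label{t:space}
Let $d\ge3$. A set $E\subset\R^d$ is packable if and only if $C_1(E)=0$.

Moreover, if $E\subset[0,1]^d$, then the infimum of the volumes of the sets that contain a sphere with radius in $[1,2]$ around every point of $E$ is comparable to $C_1(E)$, with constants depending only on $d$.
\end{theorem}

It follows that for $d\ge3$ the critical exponent is $\alpha=1$. In the plane, zero capacity is still sufficient for packability, but by Theorem~\ref{t:plane} it is not necessary. There we determine the exact exponent, but we do not obtain a description of all packable sets.

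Sets of centres of dimension one have been studied under restrictions on the radii. Simon and Taylor \cite{ST} showed that for a constant radius and a set of finite length the answer is decided by rectifiability. Bongers, Bright, Marshall and Taylor \cite{BBMT} treated rectifiable sets with a regular radius function; see also \cite{ILT}. For arbitrary radii, the lower bound in Theorem~\ref{t:space} is a known type of energy estimate, essentially due to Mitsis \cite{Mi,Mi2}, and the new part is the converse. In the plane, Wolff's Fourier analytic proof loses a power of the scale, and as far as we know no gauge $h_\alpha$ was known to force positive area. Our proof uses no Fourier analysis.

We start from the method of K\"ok\'enyesi \cite{Ko}. He encodes a family of surfaces by a set of points, so that slices of the union become curved projections of the code set. He then shows that Talagrand's construction makes every one of these projections null. In that construction the pieces are tilted a little each time they are halved, so each projection is tangent to them at some scale.

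We encode the sphere $S(x,r)$ by the point $(x,r)$. In the plane we put
\[e(\phi)=(\cos\phi,\sin\phi),\qquad p_\phi(x,r)=x\cdot e(\phi)+r.\]
In Section~\ref{s:code} we carry out the tilting along the light cone and prove the following lemma. Lebesgue measure is denoted by $|\cdot|$.

\begin{lemma}\label{l:code}
There is a compact set $K\subset\R^2\times[1,2]$ such that
\begin{enumerate}[\upshape(i)]
\item $|p_\phi(K)|=0$ for every $\phi$;
\item for every $t\ge0$ the union of the circles $S(x,r+t)$, $(x,r)\in K$, has area zero;
\item the projection $E$ of $K$ to $\R^2$ has $\cH^{h_2}(E)>0$.
\end{enumerate}
\end{lemma}

Along the light cone the contact is of second order. This leaves room to place parallel copies of the pieces next to each other, and it is the source of the exponent $2$. Second order contact was used by Yang and Zhong \cite{YZ} to pack curves of every curvature, and slowly turning Cantor sets appear in the work of Joyce and M\"orters \cite{JM}.

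Sections~\ref{s:count} and~\ref{s:union} show that no code set does better. The main step is Lemma~\ref{l:gain}, which saves a power of the angle in the count of tangencies and so allows us to sum over all angles. In Section~\ref{s:random} we shift the pieces of the code set at random and prove Theorem~\ref{t:space}. Consequences for restricted projections and for Besicovitch sets of discs are given at the end of that section.

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$.

\section{Tilting along the light cone, proof of Lemma~\ref{l:code}}\label{s:code}

\subsection{Construction of $K$}
Let $e^\perp(\phi)=(-\sin\phi,\cos\phi)$ and fix a large integer $k_0$. For $k\ge k_0$ put
\[\tau_k=\frac1{k\log k},\qquad\theta_k=\sum_{k_0\le j<k}\tau_j,\qquad\ell_k=2^{-k}\Big(1+\frac1k\Big).\]
Note that $\theta_k\to\infty$. We use two sequences of digits. The digit $\omega_k$ is $0$ or $1$. The digit $\eta_k$ is in $\{0,1,2,3\}$ if $k$ is a power of two, and it is $0$ otherwise. Let $K$ be the set of all points $(x,r)$ of the form
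\[x=\sum_{k\ge k_0}\Big(\omega_k\ell_k\,e(\theta_k)+10\eta_k\tau_k2^{-k}e^\perp(\theta_k)\Big),\qquad r=2-\sum_{k\ge k_0}\omega_k\ell_k.\]
This is a compact subset of $\R^2\times[1,2]$. Fixing the digits of index less than $k$ gives a \emph{piece of generation $k$}. There are $\approx k^22^k$ such pieces.

\subsection{The projections and the circles}
Let $\phi\in[\theta_k,\theta_{k+1}]$. For $j\ge k$ we have $|\theta_j-\phi|\le(j-k+1)\tau_k$. Hence the digits of index $j$ contribute $O((j-k+1)\tau_k2^{-j})$ to $x\cdot e^\perp(\phi)$. To $p_\phi(x,r)$ they contribute
\[\omega_j\ell_j(\cos(\phi-\theta_j)-1)+10\eta_j\tau_j2^{-j}\sin(\phi-\theta_j)=O\big((j-k+1)^2\tau_k^22^{-j}\big).\]
So if $(x,r)$ and $(x',r')$ lie in the same piece of generation $k$, then
\begin{equation}\label{e:plank}
|(x-x')\cdot e^\perp(\phi)|\lesssim\tau_k2^{-k},\qquad|p_\phi(x,r)-p_\phi(x',r')|\lesssim\tau_k^22^{-k}.
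\end{equation}
It follows that $|p_\phi(K)|\lesssim k^2\tau_k^2=1/\log^2k$. Modulo $2\pi$, every angle lies in $[\theta_k,\theta_{k+1}]$ for infinitely many $k$. This proves (i).

Now fix $t\ge0$ and a point $(x',r')$ in a piece of generation $k$. Let $(x,r)$ be in the same piece, let $\phi\in[\theta_k,\theta_{k+1}]$, and let $w=x+(r+t)e(\phi)$. By \eqref{e:plank},
\[w-x'=\big(r'+t+O(\tau_k^22^{-k})\big)e(\phi)+O(\tau_k2^{-k})e^\perp(\phi).\]
Thus $w-x'$ has length $r'+t+O(\tau_k^22^{-k})$ and argument $\theta_k+O(\tau_k)$. These points $w$ cover an area $O(\tau_k^32^{-k})$, with a constant depending on $t$. All pieces of generation $k$ together give an area $O(\tau_k/\log^2k)$.

Sum this over $k=n,n+1,\dots$ until the angles $\tau_k$ add up to a full turn. We find that the union of the circles has area $O(1/\log^2n)$. As $n$ is arbitrary, (ii) follows.

\subsection{The size of the set of centres}
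Suppose that the digits of $x$ and $x'$ first differ at index $k$. If $\omega_k\ne\omega_k'$, then
\[|(x-x')\cdot e(\theta_k)|\ge\ell_k-\sum_{j>k}\ell_j-O(\tau_k^22^{-k})\ge2^{-k}\Big(\frac1{k(k+1)}-O(\tau_k^2)\Big).\]
If $\omega_k=\omega_k'$ and $\eta_k\ne\eta_k'$, then
\[|(x-x')\cdot e^\perp(\theta_k)|\ge\tau_k\Big(10\cdot2^{-k}-2\sum_{j>k}(j-k)2^{-j}-30\sum_{j\ge2k}2^{-j}\Big)\ge5\tau_k2^{-k}.\]
Since $k_0$ is large, in both cases $|x-x'|\gtrsim2^{-k}/k^2$.

Let $B$ be a disc of radius $2^{-n}$ with $n$ large, and put $m=n-\lceil3\log_2n\rceil$. By the above, all points of $E\cap B$ have the same digits of index less than $m$. At most one index in $[m,n)$ is a power of two, and we fix the corresponding digit $\eta$. Then
\[x\cdot e(\theta_n)=\text{const}+\sum_{m\le k<n}\omega_kc_k+O(2^{-n}),\qquad c_k=\ell_k\cos(\theta_n-\theta_k).\]
For $m\le k<n-1$ we have
\[\frac{c_k}{2c_{k+1}}\ge\Big(1+\frac1{k(k+2)}\Big)\big(1-O(\tau_n^2\log n)\big)\ge1.\]
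Therefore different strings $(\omega_k)_{m\le k<n}$ give sums that differ by at least $c_{n-1}\approx2^{-n}$. So $B$ meets the projections of only $O(1)$ pieces of generation $n$.

Choosing the digits independently and uniformly defines a probability measure on $E$. It gives $B$ mass $O(2^{-n}/n^2)$, and (iii) follows from the mass distribution principle. \qed

\section{Counting tangencies}\label{s:count}

\subsection{Red and blue functions}
Let $0<\kappa\le1/10$; its value will be fixed in Lemma~\ref{l:gain}. Call $u\in C^2[-1,2]$ \emph{red} if $|u''|\le\kappa$, and \emph{blue} if $|u''-1|\le\kappa$. Call $u$ \emph{algebraic} if it is a linear combination of $q_0,\sqrt{q_1},\sqrt{q_2}$, where the $q_i$ are polynomials of degree at most two and $q_1,q_2$ are positive on $[-1,2]$.

For $0<\sigma\le1$, a \emph{$\sigma$-cell} is a triple
\[R=(s_R,y_R,v_R)\in\sigma\Z\times\sigma^2\Z\times\sigma\Z,\qquad0\le s_R<1.\]
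Put $L_R(s)=y_R+v_R(s-s_R)$. We say that $u$ \emph{$C$-touches} $R$ if
\[|u(s_R)-y_R|\le C\sigma^2,\qquad|u'(s_R)-v_R|\le C\sigma,\]
and that $u$ \emph{touches} $R$ if this holds with $C=4$. For fixed $C$, a function $C$-touches $O(1)$ cells with a given $s_R$, hence $O(1/\sigma)$ cells in all.

Given at most $N$ red and at most $N$ blue functions, call a cell \emph{shared} if it is touched by a function of each colour. Let $T$ be the number of shared cells.

\subsection{Two bounds for the number of shared cells}
Apart from a factor $N^\eps$, the first bound is a case of Wolff's rectangle estimate \cite{Wo}. Our proof combines the lifting of Ellenberg, Solymosi and Zahl \cite{ESZ} with Guth's use of bisecting polynomials \cite{Gu1}.

\begin{lemma}\label{l:32}
If the functions are algebraic, then $T\lesssim N^{3/2}$.
\end{lemma}

\begin{proof}
Since $T\lesssim N/\sigma$, we may assume that $\sigma<1/50$. For a shared cell let
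\[\Omega_R=\{(s,y,v):|s-s_R|<\sigma,\ |y-L_R(s)|<\sigma^2,\ |v-v_R|<\sigma\}.\]
By the polynomial ham sandwich theorem (see \cite{Gu1}) there is a nonzero polynomial $P$ of degree $O(T^{1/3})$ that is positive on half of the volume of each $\Omega_R$ and negative on the other half. For $c=(c_1,c_2)$ put
\[P_{u,c}(s)=P\big(s,\,u(s)+\sigma^2c_1,\,u'(s)+\sigma c_2\big).\]
Here $P$ is evaluated on an arc of an irreducible algebraic curve of bounded degree. By B\'ezout's theorem, $P_{u,c}$ has $O(T^{1/3})$ zeros unless it vanishes identically. The latter happens only for a null set of $c$, because the zero set of $P$ is null.

Let $J_R=[s_R-50\sigma,s_R+50\sigma]$. Let $Z(u,R)$ be the set of $c\in[-10^4,10^4]^2$ for which $P_{u,c}$ has a zero in $J_R$. Summing over the cells touched by a given $u$, we get $\sum_R|Z(u,R)|\lesssim T^{1/3}$. We claim that if a red $u$ and a blue $\tilde u$ touch $R$, then
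\begin{equation}\label{e:cut}
|Z(u,R)|+|Z(\tilde u,R)|\gtrsim1.
\end{equation}
This gives $T\lesssim NT^{1/3}$, and the lemma follows.

Write $Z=Z(u,R)$ and $\tilde Z=Z(\tilde u,R)$. We may assume that $|Z|\le1$. For $c\notin Z$ let $\chi(c)$ be the sign of $P_{u,c}$ on $J_R$. In the coordinates $(s/\sigma,c)$ the set $\Omega_R$ has volume $8$, and $c\in[-10,10]^2$ on it. So each of the sets $\{\chi=1\}$ and $\{\chi=-1\}$ meets $[-10,10]^2$ in area at least $2-|Z|\ge1$. By averaging, there is a vector $\xi\in[-20,20]^2$ such that $\chi(c)=1$ and $\chi(c+\xi)=-1$ for a set of $c\in[-10,10]^2$ of area at least $1/1600$.

Put $g=\tilde u-u$ and $\Gamma(s)=(g(s)/\sigma^2,g'(s)/\sigma)$, so that $P_{\tilde u,c}(s)=P_{u,c+\Gamma(s)}(s)$. Both coordinates of $\Gamma$ are at most $2000$ in absolute value on $J_R$. For $s,s'\in J_R$ and $c\in[-100,100]^2$ we obtain
\begin{equation}\label{e:chord}
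\chi(c+\Gamma(s)-\Gamma(s'))=\chi(c),
\end{equation}
unless one of these two arguments is in $Z$, or $c-\Gamma(s')\in\tilde Z$.

The vector $\xi$ is a sum of two chords $\Gamma(s)-\Gamma(s')$ with $s,s'\in J_R$. Indeed, $0.8\le g''\le1.2$, and $g$ has its minimum at a point $s_0$ within $10\sigma$ of $s_R$. A chord between $s_0$ and a point within $8\sigma$ of it matches the first coordinate of $\xi$, and its second coordinate is at most $10$ in absolute value. A chord between two points where $g$ takes equal values, at most $38\sigma$ apart, then corrects the second coordinate.

Applying \eqref{e:chord} twice gives $3|Z|+2|\tilde Z|\ge1/1600$, which proves \eqref{e:cut}.
\end{proof}

If the second derivatives are constant up to $\sigma^2$, then tangencies become incidences between points and lines, and Sz\'ekely's method \cite{Sz} applies. We use the crossing lemma: a drawing of a simple graph with $n$ vertices and $m\ge4n$ edges has $\gtrsim m^3/n^2$ crossings.

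\begin{lemma}\label{l:43}
If $\kappa\le\sigma^2$, then $T\lesssim N^{4/3}+N\sigma^{-1/3}$.
\end{lemma}

\begin{proof}
Changing values and slopes on $[0,1]$ by at most $\sigma^2$, we may take the red functions to be $u=a+bs$ and the blue ones to be $\tilde u=\tilde a+\tilde bs+s^2/2$. The shared cells are now $5$-touched by both colours. Assign to $u$ the point $(b,a+b^2/2)$, and to $\tilde u$ the line $Y=\tilde bX+\tilde a-\tilde b^2/2$. The function $\tilde u-u$ has its minimum at $s=b-\tilde b$, and the minimum value is the height of the line above the point. So if both functions $5$-touch $R$, then the point is within vertical distance $O(\sigma^2)$ of the line, and
\begin{equation}\label{e:where}
s_R=b-\tilde b+O(\sigma).
\end{equation}

Choose one such point and one such line for each shared cell. Let $C$ be a large constant. Say that two cells conflict if they have the same line and the abscissae of their points differ by less than $\sigma$, or if they have the same point and the slopes of their lines differ by less than $C\sigma$. By \eqref{e:where}, a cell conflicts with $O(1)$ others. We can therefore keep $\gtrsim T$ cells without conflicts.

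For each line, join the points of its remaining cells from left to right by segments. The resulting path stays within $O(\sigma^2)$ of the line, and the slope of each edge is within $O(\sigma)$ of the slope of the line. As $C$ is large, no edge belongs to two paths. We get a simple graph with at most $N$ vertices and at least $cT-N$ edges, for some constant $c>0$.

The paths of two lines can meet only above the interval $J$ on which the lines are within $O(\sigma^2)$ of each other. The number of pairs of their edges that meet is $O(1+V)$, where $V$ is the number of their vertices above $J$. If the slopes differ by at least $\sigma$, then $|J|\lesssim\sigma$, so $V\lesssim1$.

Suppose that the slopes differ by less than $\sigma$. A vertex of one path above $J$ is within $O(\sigma^2)$ of the other line. Hence, by the description of the minimum of $\tilde u-u$, the blue function of the other line $O(1)$-touches the cell of this vertex. Each blue function does this to $O(1/\sigma)$ cells. So the sum of $V$ over all such pairs of lines is $O(N/\sigma)$.

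After a small perturbation of the vertices, we have a drawing with $O(N^2+N/\sigma)$ crossings. By the crossing lemma, either $T\lesssim N$ or $T^3\lesssim N^2(N^2+N/\sigma)$.
\end{proof}

\subsection{Passing to measures}
Let $\mu_1$ and $\mu_2$ be nonzero Borel measures of mass at most one on the red and on the blue functions. Let $m_i=m_i(R)$ be the $\mu_i$-measure of the functions touching $R$. Then
\begin{equation}\label{e:triv}
\sum_Rm_i(R)\lesssim1/\sigma.
\end{equation}
For $N=1,2,4,\dots$ let $\mathcal R_N$ be the set of cells with $\frac1{2N}<\max(m_1,m_2)\le\frac1N$. Pick $N$ functions independently from each of the two normalized measures. A cell of $\mathcal R_N$ is shared with probability $\gtrsim N^2m_1m_2\gtrsim N\min(m_1,m_2)$. Hence
\begin{equation}\label{e:sample}
\sum_{R\in\mathcal R_N}\min(m_1,m_2)\lesssim\frac{\mathbb ET}N.
\end{equation}

For a fixed $\kappa$, Lemma~\ref{l:43} covers only a bounded range of scales. We iterate it, in the manner of Guth's short proof of the multilinear Kakeya inequality \cite{Gu2}.

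\begin{lemma}\label{l:gain}
There are absolute constants $\eps,\kappa\in(0,1/10]$ such that for $\sigma=1,\eps,\eps^2,\dots$ we have
\[S(\sigma):=\sum_{\sigma\text{-cells }R}\big(m_1(R)m_2(R)\big)^{0.51}\lesssim\sigma^{-0.955}.\]
\end{lemma}

\begin{proof}
Let $1/\eps$ be a large integer and let $\kappa=\eps^2$. First take $\sigma=\eps$. By \eqref{e:triv}, the cells with $\max(m_1,m_2)\le\eps^{5/2}$ contribute at most
\[\eps^{0.05}\sum_R\sqrt{m_1m_2}\lesssim\eps^{-0.95}.\]
The other cells lie in the classes $\mathcal R_N$ with $N<\eps^{-5/2}$. By \eqref{e:sample} and Lemma~\ref{l:43}, the sum of $\min(m_1,m_2)$ over them is $O(\eps^{-5/6})$. By \eqref{e:triv} and the Cauchy--Schwarz inequality, the sum of $\sqrt{m_1m_2}$ over them is $O(\eps^{-11/12})$. Thus $S(\eps)\lesssim\eps^{-0.95}$, with a constant independent of $\eps$.

Fix $\eps$ so small that this constant is at most $\eps^{-0.005}$. By homogeneity, for measures of arbitrary masses $M_1$ and $M_2$ we get
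\begin{equation}\label{e:block}
S(\eps)\le\eps^{-0.955}(M_1M_2)^{0.51}.
\end{equation}

Now let $\sigma=\eps^k$. To an $\eps\sigma$-cell $R$ we assign a $\sigma$-cell $R^*=(s^*,y^*,v^*)$, its parent. Take $s^*\le s_R<s^*+\sigma$, and let $y^*$ and $v^*$ be the allowed values nearest to $L_R(s^*)$ and $v_R$. If $u$ touches $R$, then $|u''|\le2$ gives
\[|u(s^*)-L_R(s^*)|\le(4\eps^2+4\eps+1)\sigma^2,\qquad|u'(s^*)-v_R|\le(4\eps+2)\sigma.\]
So $u$ touches $R^*$.

The map $u\mapsto\sigma^{-2}u(s^*+\sigma\,\cdot)$ preserves the colours and turns the children of $R^*$ into $\eps$-cells. Apply \eqref{e:block} to the images of $\mu_1$ and $\mu_2$ restricted to the functions touching $R^*$. It shows that the children of $R^*$ contribute at most $\eps^{-0.955}(m_1(R^*)m_2(R^*))^{0.51}$ to $S(\eps\sigma)$. Hence $S(\eps\sigma)\le\eps^{-0.955}S(\sigma)$. Finally, $S(1)\lesssim1$ by \eqref{e:triv}.
\end{proof}

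\section{Unions of circles, proof of Theorem~\ref{t:plane}}\label{s:union}

From now on $\eps$ and $\kappa$ are the constants of Lemma~\ref{l:gain}. Fix $\alpha>2$, and choose $\gamma\in(1/4,1/2)$ with $\alpha\gamma>1$. Constants may depend on these numbers, but not on the parameters $\delta$, $D$ and $\lambda$ below.

\subsection{The overlap of two colours}

\begin{lemma}\label{l:two}
Let $\mu_1$ and $\mu_2$ be measures of mass at most one on the red and on the blue algebraic functions. Let $D,\delta>0$ and put
\[\rho_i(s,y)=D\delta^{-1}\mu_i\{u:|u(s)-y|\le\delta\}.\]
Then
\[\int_0^1\!\!\int_\R\frac{\rho_1\rho_2}{\max(1,\rho_1,\rho_2)}\,dy\,ds\lesssim D^{1+\gamma}.\]
\end{lemma}

\begin{proof}
The numerator is $D^2\delta^{-2}$ times the measure of the pairs $(u,\tilde u)$ whose values at $s$ are both within $\delta$ of $y$. For such a pair, $g=\tilde u-u$ is convex and $|g(s)|\le2\delta$. Define the \emph{angle} of the triple $(s,u,\tilde u)$ as the smallest $\sigma\in\{1,\eps,\eps^2,\dots\}$ with $|g'(s)|\le\sigma$ and $2\delta\le\sigma^2$, if there is one. We split the numerator according to the angle.

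If there is no angle, then $|g'(s)|>1$ or $2\delta>1$. For a given pair, such $s$ form a set of length $O(\delta)$, and for each $s$ the possible $y$ form a set of length at most $2\delta$. So this part of the integral is $O(D^2)$. It is also at most $\iint\rho_1\le2D$, hence it is $O(D^{1+\gamma})$.

If the angle is $\sigma$, then $|g'(s)|>\eps\sigma$ or $2\delta>\eps^2\sigma^2$. For a given pair, such $s$ form a set of length $O(\delta/\sigma)$. In the first case this follows from convexity. In the second it holds because $\{|g'|\le\sigma\}$ has length $O(\sigma)$.

Assign to a triple of angle $\sigma$ the $\sigma$-cell $R$ with $s_R\le s<s_R+\sigma$ for which $y_R$ and $v_R$ are nearest to $u(s_R)$ and $u'(s_R)$. We have $|g(s_R)|\le3\sigma^2$ and $|g'(s_R)|\le3\sigma$, so both functions touch $R$. Bound the denominator from below by $\rho_2$, by $\rho_1$ and by $1$ in turn. We see that the triples assigned to $R$ contribute
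\[\lesssim\sigma D\min\big(m_1,\,m_2,\,Dm_1m_2/\sigma^2\big).\]

Let $W_\sigma$ be the sum of this quantity over all $\sigma$-cells. By \eqref{e:sample} and Lemma~\ref{l:32},
\[W_\sigma\lesssim\sigma D\sum_{N=1,2,4,\dots}N^{1/2}\min\Big(1,\frac D{N\sigma^2}\Big)\lesssim D^{3/2}.\]
The minimum is also at most $(\sqrt{m_1m_2})^{0.98}(Dm_1m_2/\sigma^2)^{0.02}$. So by Lemma~\ref{l:gain},
\[W_\sigma\le D^{1.02}\sigma^{0.96}S(\sigma)\lesssim D^{1.02}\sigma^{0.005}.\]
A weighted geometric mean of the two bounds gives $W_\sigma\lesssim D^{1+\gamma}\sigma^\beta$ with some $\beta>0$. It remains to sum over $\sigma$.
\end{proof}

\subsection{Summing over distances}
Let $I$ be a compact interval in the interior of a compact interval $I'$, and let $Z\subset\R^3$ be compact. Consider functions $u_z$, $z\in Z$, on $I'$. We assume that each is of the form $q_0$ or $q_0+\sqrt{q_1}$, where $q_0$ and $q_1>0$ are polynomials of degree at most two. We also assume that for some $c>0$, every difference $g=u_{z'}-u_z$ satisfies
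\begin{equation}\label{e:cine}
\|g\|_{C^3(I')}\lesssim|z-z'|,\qquad|g|+|g'|+|g''|\ge c|z-z'|\quad\text{on }I'.
\end{equation}

\begin{lemma}\label{l:slices}
Suppose that $Z$ carries a nonzero measure $\mu$ with $\mu(B(z,t))\lesssim h_\alpha(t)$ for all $z$ and all small $t$. Then $\{u_z(s):z\in Z\}$ has positive length for almost every $s\in I$.
\end{lemma}

\begin{proof}
On $I\times\R$ put $\rho(s,y)=\delta^{-1}\mu\{z:|u_z(s)-y|\le\delta\}$, and define $\rho_Q$ in the same way from $\mu|_Q$. We claim that for all $\lambda,\delta>0$,
\begin{equation}\label{e:ui}
\iint_{\{\rho>\lambda\}}\rho\lesssim\lambda^{-\gamma}.
\end{equation}

Let $M$ be a large constant. Off the diagonal, we cover $Z\times Z$ by disjoint products $Q\times Q'$ of dyadic cubes with equal side $\ell(Q)$ and with $\operatorname{dist}(Q,Q')\approx M\ell(Q)$. Each cube occurs in $O(1)$ products. Since $\mu$ has no atoms,
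\begin{equation}\label{e:whitney}
\iint_{\{\rho>\lambda\}}\rho\le\iint\frac{\rho^2}{\max(\lambda,\rho)}\le\sum_{Q\times Q'}\iint\frac{\rho_Q\rho_{Q'}}{\max(\lambda,\rho_Q,\rho_{Q'})}.
\end{equation}
Cut $I$ into intervals of a small constant length $l$. Fix one of them, $[s_0,s_0+l]$, and one product of positive measure. Put $t=\operatorname{dist}(Q,Q')$ and $m=\max(\mu(Q),\mu(Q'))$. We show that the corresponding integral is
\begin{equation}\label{e:one}
\lesssim m\Big(\frac m{\lambda t}\Big)^\gamma.
\end{equation}

Pick $z_0\in Q\cap Z$ and $z_1\in Q'\cap Z$, and let $b=(u_{z_1}-u_{z_0})''(s_0)$. By \eqref{e:cine}, if $M$ is large and $l$ is small, then for $z\in Q\cap Z$ and $z'\in Q'\cap Z$ we have
\[|(u_z-u_{z_0})''|\le\kappa ct/4,\qquad|(u_{z'}-u_z)''-b|\le\kappa ct/4\]
on $[s_0-l,s_0+2l]\subset I'$.

\emph{First case: $|b|\ge ct/4$.} The algebraic function
\[s\mapsto\frac{(u_z-u_{z_0})(s_0+ls)}{bl^2}\]
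is red for $z\in Q$ and blue for $z\in Q'$. Apply Lemma~\ref{l:two} to the images of $\mu|_Q/m$ and $\mu|_{Q'}/m$, with $D=m/(\lambda|b|l^2)$ and with $\delta/(|b|l^2)$ in place of $\delta$. In the new variables, $\rho_1$ and $\rho_2$ are $\rho_Q/\lambda$ and $\rho_{Q'}/\lambda$. So our integral is $\lesssim\lambda|b|l^3D^{1+\gamma}$. As $|b|\approx t$, this is \eqref{e:one}.

\emph{Second case: $|b|<ct/4$.} Now $g=u_{z'}-u_z$ satisfies $|g''|\le ct/2$, and hence $|g|+|g'|\ge ct/2$. If $\delta<ct/8$ and $|g|\le2\delta$ somewhere on our interval, then $|g'|\ge ct/8$ on all of it. So for every $\delta$, the set $\{|g|\le2\delta\}$ has length $O(\delta/t)$ there. Our integral is therefore $O(m^2/(\lambda t))$. It is also $O(m)$, and \eqref{e:one} follows again.

By \eqref{e:one}, the right side of \eqref{e:whitney} is
\[\lesssim\lambda^{-\gamma}\sum_{\ell(Q)\lesssim1}\mu(Q)\Big(\frac{\mu(Q)}{\ell(Q)}\Big)^\gamma\lesssim\lambda^{-\gamma}\sum_{k\ge1}k^{-\alpha\gamma}\lesssim\lambda^{-\gamma}.\]
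This proves \eqref{e:ui}.

Let $X$ be the set of $s\in I$ for which the compact set $\{u_z(s):z\in Z\}$ is null. The area of $\{\rho>0\}\cap(X\times\R)$ tends to zero as $\delta\to0$. On the other hand, the integral of $\rho$ over this set is $2|X|\mu(Z)$. By \eqref{e:ui} we get $|X|\lesssim\lambda^{-\gamma}$ for every $\lambda$, so $|X|=0$.
\end{proof}

\subsection{Proof of the main result}\label{s:select}
The radii in the definition of a packable set need not be measurable. We deal with this as follows, in any dimension.

Suppose that $A$ contains a sphere around every point of $E$. Enlarge $A$ to a $G_\delta$ set of the same outer measure. The codes of the spheres contained in $A$ form a $G_\delta$ set, so their centres form an analytic set $E^*\supset E$. Let $\mu_0$ be a finite measure on $E^*$. By the Jankov--von Neumann selection theorem and Lusin's theorem, there is a compact set $Z$ of these codes that projects injectively onto a set carrying at least half of $\mu_0$. We lift this part of $\mu_0$ to a measure $\mu$ on $Z$. The same applies if only radii in $[1,2]$ are allowed.

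\begin{proof}[Proof of Theorem~\ref{t:plane}]
For $\alpha\le2$ the set $E$ of Lemma~\ref{l:code} is an example.

Let $\alpha>2$ and $\cH^{h_\alpha}(E)>0$, and let $A$ contain a circle around every point of $E$. By Frostman's lemma for analytic sets \cite{Ca}, $E^*$ carries a nonzero measure $\mu_0$ with $\mu_0(B(x,t))\le h_\alpha(t)$ for small $t$. Its lift $\mu$ satisfies the same bound.

Restrict $\mu$ and $Z$ to a small closed ball around a point $(x_1^*,x_2^*,r^*)$ of the support. On a small interval around $x_1^*$ consider the arcs
\[u_z(s)=x_2+\sqrt{r^2-(s-x_1)^2},\qquad z=(x_1,x_2,r).\]
They depend smoothly on $z$ and $s$. At $s=x_1$ the map $z\mapsto(u_z(s),u_z'(s),u_z''(s))$ has the invertible differential $(dx_2+dr,\ dx_1/r,\ dr/r^2)$. So \eqref{e:cine} holds if the ball and the interval are small enough. By Lemma~\ref{l:slices} and Fubini's theorem, $A$ has positive area.
\end{proof}

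\section{Random radii, proof of Theorem~\ref{t:space}}\label{s:random}

We again build the code set by subdividing and shifting its pieces, but now the shifts are random. Lyons \cite{Ly} related percolation on trees to capacity, and Bateman and Katz \cite{BK} brought this into Kakeya constructions. We adapt the first-hit argument of Benjamini, Pemantle and Peres \cite{BPP}. Some of our events exclude each other, and base $4$ is chosen to absorb the resulting loss.

\begin{lemma}\label{l:hit}
Let $d\ge2$ and let $Q_0\subset\R^d$ be a half-open cube of diameter $1/4$. There is a random Borel function $a\colon Q_0\to[0,1]$ such that for every $2$-Lipschitz function $g$ and every open set $G$,
\[\mathbb P\big(a(x)=g(x)\text{ for some }x\in G\cap Q_0\big)\lesssim C_1(G).\]
\end{lemma}

\begin{proof}
Subdivide $Q_0$ into half-open $4$-adic cubes, and $[0,1]$ into closed $4$-adic intervals. Put $I_{Q_0}=[0,1]$. For every child $Q'$ of a cube $Q$, let $I_{Q'}$ be one of the four children of $I_Q$, with all choices uniform and independent. Let $a(x)$ be the common point of the intervals $I_Q$ with $x\in Q$.

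Fix $n$. A \emph{leaf} is a pair $(Q,I)$ of generation $n$ such that $\overline Q\subset G$ and $I$ meets $g(Q)$. It is \emph{alive} if $I_Q=I$, which has probability $4^{-n}$. Let $p$ be the probability that some leaf is alive. The unions of the cubes of generation $n$ with $\overline Q\subset G$ increase to $G\cap Q_0$, so it suffices to show that $p\lesssim C_1(G)$.

Order the cubes of generation $n$ lexicographically. Let $\nu(Q,I)$ be the probability that $(Q,I)$ is the first leaf alive; these numbers add up to $p$. For larger cubes and intervals, let $\nu(Q,I)$ be the sum over the leaves whose cube lies in $Q$ and whose interval lies in $I$.

Let $A_k$ be the sum of $\nu(Q,I)^2$ over all $Q$ and $I$ of generation $k$. Let $B_k$ be the same sum with $Q$ of generation $k+1$ and $I$ of generation $k$. The set $g(Q)$ meets at most two intervals of the generation of $Q$, and therefore $B_k\le2A_{k+1}$.

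Let $(Q,I)$ and $(Q',I')$ be leaves with $Q$ before $Q'$, and let $k$ be the generation of the last common ancestor of $Q$ and $Q'$. Call the leaves \emph{compatible} if $I$ and $I'$ have the same ancestor in generation $k$. The event that $(Q,I)$ is the first leaf alive does not involve the choices made at the ancestors of $Q'$ of generations $k+1,\dots,n$. Hence
\[4^{-n}\ge\nu(Q',I')+\sum4^{k-n}\nu(Q,I),\]
where we sum over the earlier leaves compatible with $(Q',I')$. Multiplying by $4^n\nu(Q',I')$ and summing over all leaves, we get
\[p\ge4^nA_n+\frac12\sum_{k<n}4^k(A_k-B_k)\ge\frac14\sum_{k\le n}4^kA_k.\]

Spread the mass of each leaf uniformly over its cube. This gives a measure $\mu$ of mass $p$ with compact support in $G$. The sum of $\mu(Q)^2$ over generation $k$ is at most $2A_k$ for $k\le n$, and at most $2A_n4^{-d(k-n)}$ for $k>n$. Since $d\ge2$,
\[\iint\frac{d\mu\,d\mu}{|x-x'|}\lesssim\sum_{k\ge0}4^k\sum_{Q\text{ of generation }k}\mu(Q)^2\lesssim p.\]
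Thus, if $p>0$, then $\mu/p$ has energy $O(1/p)$, and so $C_1(G)\gtrsim p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:space}]
Take the spheres $S(x,1+a(x))$, $x\in G\cap Q_0$. They lie in a ball of radius $3$. A point $w$ is on one of them exactly when $a(x)=|w-x|-1$ for some $x\in G\cap Q_0$. This condition defines an analytic set of pairs consisting of $w$ and the random choices, so Fubini's theorem applies. By Lemma~\ref{l:hit}, the expected volume of the union is $O(C_1(G))$.

Covering $E$ by cubes $Q_0$, we get the upper bound in the theorem. If $C_1(E)=0$, we use a sequence of open sets $G\supset E$ whose capacities tend to zero. Then the spheres centred in $E$ almost surely have a null union, so $E$ is packable. This part of the proof also works for $d=2$.

For the lower bound, let $A$ contain a sphere with radius in $[1,2]$ around every point of $E$, and let $C_1(E)>0$. Analytic sets are capacitable \cite{Ca}, so $E^*$ carries a probability measure $\mu_0$ of energy at most $2/C_1(E)$. Take $Z$ and $\mu$ as in Section~\ref{s:select}. For $z=(x,r)\in Z$ and small $\delta$, the shell
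\[\Sigma_z=\big\{w:\big||w-x|^2-r^2\big|\le\delta\big\}\]
has volume $\approx\delta$.

Subtracting the defining functions of two shells shows that $\Sigma_z\cap\Sigma_{z'}$ lies in a slab of width $2\delta/|x-x'|$. For $d\ge3$, a slab of width $t$ meets a sphere of radius $\approx1$ in surface area $O(t)$. Hence $|\Sigma_z\cap\Sigma_{z'}|\lesssim\delta^2/|x-x'|$. The Cauchy--Schwarz inequality, applied to $\int1_{\Sigma_z}\,d\mu(z)$, gives $|\bigcup_{z\in Z}\Sigma_z|\gtrsim C_1(E)$. Since $Z$ is compact, letting $\delta\to0$ yields $|A|\gtrsim C_1(E)$.

Finally, a packable set is a countable union of bounded sets on each of which the radii lie in some interval $[2^j,2^{j+1}]$. By scaling and the lower bound, each of these has capacity zero, and so does their union.
\end{proof}

\begin{cor}
Let $d\ge3$ and $\alpha>0$. There is a packable set $E\subset\R^d$ with $\cH^{h_\alpha}(E)>0$ if and only if $\alpha\le1$.
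\end{cor}

\begin{proof}
A set of capacity zero lies in a $G_\delta$ set of capacity zero. For $\alpha>1$ such a set is $\cH^{h_\alpha}$-null, because a Frostman measure for $h_\alpha$ has finite energy.

For $\alpha\le1$ take a planar four-corner Cantor set with $4^k$ squares of side $(k+2)4^{-k}$ in generation $k$. Its uniform measure shows that it has positive $\cH^{h_1}$-measure. By the Cauchy--Schwarz inequality, every probability measure on it has energy $\gtrsim\sum1/(k+2)=\infty$.
\end{proof}

Answering a question from \cite{KOV}, Harris \cite{Ha} proved that a Borel set in $\R^3$ of dimension greater than one has an image of positive length under almost every $p_\phi$. The exact logarithmic threshold is the following.

\begin{cor}
If $K\subset\R^3$ is analytic and $\cH^{h_\alpha}(K)>0$ for some $\alpha>2$, then $|p_\phi(K)|>0$ for almost every $\phi$. For $\alpha=2$, every one of these projections can be null.
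\end{cor}

\begin{proof}
With $s=\tan(\phi/2)$ we have
\[(1+s^2)p_\phi(x,r)=x_1(1-s^2)+2x_2s+r(1+s^2).\]
These polynomials satisfy \eqref{e:cine} on every compact interval, so Frostman's lemma and Lemma~\ref{l:slices} give the first statement. The second follows from Lemma~\ref{l:code}.
\end{proof}

\begin{cor}
Let $d\ge2$ and let $E$ be a set of unit vectors in $\R^d$. There is a null set that contains, for every $x\in E$, a closed $(d-1)$-dimensional unit disc perpendicular to $x$ if and only if $C_1(E)=0$.
\end{cor}

\begin{proof}
If $C_1(E)=0$, centre the discs at the points $a(x)x$ and apply Lemma~\ref{l:hit} to $g(x)=w\cdot x$ for $|w|\le2$. For the converse we may assume that $E$ lies in a small cap. The $\delta$-neighbourhoods of two discs with normals $x,x'$ in this cap meet in volume $O(\delta^2/|x-x'|)$, and we conclude as in the proof of Theorem~\ref{t:space}.
\end{proof}

\end{document}
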